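# Approximation schemes for multi-level facility location in doubling and minor-free metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Multi-level Facility Location the candidate facilities are divided into $k$ levels, and every client has to travel through an open facility of each level, in order. The objective is the sum of the opening costs and the travel costs. We present two deterministic $(1+\varepsilon)$-approximation algorithms, both for arbitrary demands and opening costs:

- *Doubling metrics*: in doubling dimension $d$, the running time is $2^{(2^d/\varepsilon)^{O(d)}}\cdot n^{O(1)}$, for any number of levels.
- *Planar and minor-free graphs*: the running time is $2^{(\min\{k,\log n\}/\varepsilon)^{O(1)}}\cdot n^{O(1)}$. This is an EPTAS for every fixed $k$, and a QPTAS for unrestricted $k$.

To our knowledge, no approximation scheme was known for any $k\ge 2$, even in the Euclidean plane.

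Both algorithms rest on a *price function*. This is a $1$-Lipschitz function on the metric space whose total over the clients is $O(\mathrm{OPT})$, and allowing every client to pay its price instead of being served does not change the optimum.

## 1 Introduction

An instance of Multi-level Facility Location consists of a finite metric space $(V,\operatorname{dist})$, a nonempty set $C\subseteq V$ of *clients* with demands $w(c)>0$, and disjoint nonempty sets $F_1,\dots,F_k$ of *facilities*, called *levels*. Every facility $f\in F=F_1\cup\dots\cup F_k$ is located at a point of $V$ and has an opening cost $\mathsf{open}(f)\ge0$. Several facilities may share a location. A *chain* is a tuple $P=(f_1,\dots,f_k)\in F_1\times\dots\times F_k$, and for $v\in V$ we write
$$\mathsf{len}(v,P)=\operatorname{dist}(v,f_1)+\sum_{i=1}^{k-1}\operatorname{dist}(f_i,f_{i+1}).$$
For $S\subseteq F$, let $\varphi_S(v)$ be the minimum of $\mathsf{len}(v,P)$ over the chains contained in $S$, or $+\infty$ if there are none. The task is to minimize
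$$\mathsf{cost}(S)=\mathsf{open}(S)+\sum_{c\in C}w(c)\,\varphi_S(c).$$
We put $n=|V|+|F|$, so $k\le n$, and denote the optimum by $\mathrm{OPT}$.

This is the standard model of a distribution network made of, say, shops, warehouses and factories. The case $k=1$ is the usual Facility Location with non-uniform opening costs. Shmoys, Tardos and Aardal [25] gave a constant-factor approximation for $k=2$, and Aardal, Chudak and Shmoys [1] achieved ratio $3$ for all $k$. Better ratios are known for small $k$: $1.77$ for two levels, due to Zhang [27], and $1.97$ and $2.09$ for three and four levels, due to Byrka, Li and Rybicki [6], who built on [7]. Krishnaswamy and Sviridenko [21] showed that, unless $\mathsf{NP}\subseteq\mathsf{DTIME}[n^{O(\log\log n)}]$, one cannot go below $1.539$ for two levels or below $1.61$ for general $k$.

For one level, such barriers disappear in structured metrics. Approximation schemes were given by Arora, Raghavan and Rao [3] for the Euclidean plane, and by Cohen-Addad, Feldmann and Saulpic [9] for doubling metrics. With uniform opening costs, local search is a PTAS in minor-free graphs [10], and there is an EPTAS in planar graphs [13]. (An EPTAS is a scheme with running time $f(\varepsilon)\cdot n^{O(1)}$.) For non-uniform costs in planar graphs, a PTAS was given by Cohen-Addad, Pilipczuk and Pilipczuk [12].

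We know of no such result for two or more levels. The new difficulty is that the places where demand enters level $i+1$ depend on the decisions made on the first $i$ levels. Routes may cross and double back, so a solution is not described by a single Voronoi partition. One may embed a minor-free metric into a graph of small treewidth [11, 22]. However, the width grows with $n$, and the natural dynamic program stores a distance for every level and every vertex of a bag. This gives quasi-polynomial time already for fixed $k$, and time exponential in $k$ in general.

**Our results.** In doubling metrics we give an EPTAS with no restriction on the number of levels.

**Theorem 1.** *Given an instance of Multi-level Facility Location, an upper bound $d\ge1$ on the doubling dimension of its metric, and $\varepsilon\in(0,1/2]$, a solution of cost at most $(1+\varepsilon)\mathrm{OPT}$ can be computed deterministically in time $2^{(2^d/\varepsilon)^{O(d)}}\cdot n^{O(1)}$.*

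In particular, the theorem covers Euclidean spaces of any fixed dimension. Our second result concerns shortest-path metrics.

**Theorem 2.** *Fix a graph $H$. Given an instance of Multi-level Facility Location on an edge-weighted $H$-minor-free graph, and $\varepsilon\in(0,1/2]$, a solution of cost at most $(1+\varepsilon)\mathrm{OPT}$ can be computed deterministically in time $2^{(\kappa/\varepsilon)^{O(1)}}\cdot n^{O(1)}$, where $\kappa=\min\{k,\log n\}$. The hidden constants depend only on $H$.*

This is an EPTAS for every fixed $k$, and it remains one when $k$ grows slowly.

**Corollary 3.** *For every $H$ there is $\alpha>0$ such that, on $H$-minor-free instances with $k\le(\log n)^{\alpha}$, a $(1+\varepsilon)$-approximation can be computed in time $2^{\varepsilon^{-O(1)}}\cdot n^{O(1)}$.*

*Proof.* The exponent in Theorem 2 is at most $(k/\varepsilon)^b\le k^{2b}+\varepsilon^{-2b}$ for some constant $b$. Take $\alpha=1/(2b)$. $\square$

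Our contribution concerns $k\ge2$. For minor-free graphs with unrestricted $k$ we obtain only quasi-polynomial time, and we leave open whether this case has a PTAS.

**Our techniques.** In Section 3 we compute, in any metric, a $1$-Lipschitz price function $R$. It is a multi-level counterpart of the radii of Mettu and Plaxton [24], whose sum was used by Bădoiu et al. [4] to estimate the optimum. A client may pay $R(c)$ instead of being served, and any such partial solution can be completed at no extra cost. Hence we can abandon clients that carry an $\varepsilon$-fraction of the total price. We can also abandon clients whose optimal route is almost as long as their price. Every other route stays in a region where $R$ varies by a factor $O(1/\varepsilon)$, however many levels it passes through.

We then discretize the space, with resolution proportional to $R$. Portals whose spacing grows with the distance to the nearest client, and rounded distances recorded at these portals, were used for planar $k$-Median by Cohen-Addad, Pilipczuk and Pilipczuk [13]. Our function $R$ is an additively weighted version of that distance.

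In a doubling metric (Section 4), an optimal solution splits into trees, each relevant to a bounded number of discretized clients. The best tree for such a group is found by a recurrence in the style of Dreyfus and Wagner [17] and Erickson, Monma and Veinott [18], in time polynomial in $k$. After a shifting step [5], the choice of groups becomes a covering problem of bounded treewidth.

In a minor-free graph (Section 5), one tree may serve arbitrarily many well-separated clients, so it has to be assembled from pieces. Using heavy paths [26], we first arrange that every route consists of few pieces, called *legs*. Next we divide the edge lengths by $R$ and contract a shortcut partition [8]. Weak coloring numbers [20] then allow us to follow each leg with just two edges of a graph of small treewidth. The dynamic program stores, for each portal and each rounded length, how many levels can be completed from that portal within that length.

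## 2 Preliminaries on service forests and decompositions

Logarithms are binary, and running times count arithmetic operations. A function on a set is extended to subsets by summation. Since $\varepsilon$ can be rescaled, we aim at ratio $1+O(\varepsilon)$ and assume that $1/\varepsilon\ge4$ is a power of two. Input graphs are connected and have positive edge lengths.

A function $g$ on $V$ is *$1$-Lipschitz* if $|g(u)-g(v)|\le\operatorname{dist}(u,v)$ for all $u,v$. A minimum of such functions is again $1$-Lipschitz. In particular, $\varphi_S$ is $1$-Lipschitz whenever $S$ contains a chain.

**The service forest.** Fix an optimal solution $S^\star$ and write $\varphi^\star=\varphi_{S^\star}$. We define a rooted forest on the disjoint union of $C$ and $S^\star$, treating the clients as level $0$. The facilities of level $k$ are the roots. For $i=k-1,\dots,0$, each node of level $i$ chooses a parent on level $i+1$ so as to minimize the length of its path to a root. The path starting at a client $c$ is the *route* of $c$, and its length is $\varphi^\star(c)$.

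**Doubling metrics.** A metric has doubling dimension at most $d$ if every ball can be covered by $2^d$ balls of half the radius. Iterating this gives the *packing bound*: for $0<\sigma\le\rho$, a ball of radius $\rho$ contains at most $(4\rho/\sigma)^d$ points at pairwise distances greater than $\sigma$.

**Minor-free graphs.** We need three structural results. The first is the shortcut partition of Chang et al. We state it for an absolute diameter bound, and apply it to each connected component separately.

**Theorem 4** ([8, Theorem 1.2]). *For every $H$ there is an integer $h$ with the following property. Given an edge-weighted $H$-minor-free graph and $\delta>0$, one can partition its vertices in polynomial time into connected clusters of diameter at most $\delta$. Let $Q$ be the graph obtained by contracting the clusters. If $u,v$ are at distance at most $\delta$, then their clusters are joined in $Q$ by a path with at most $h$ edges, all of whose clusters meet a shortest $u$–$v$ path.*

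**Theorem 5** ([15, 16]). *Fix $H$. Given an $H$-minor-free graph $Q$ and an integer $q\ge2$, one can partition $V(Q)$ in polynomial time into sets $X_1,\dots,X_q$ so that every graph $Q-X_j$ has treewidth $O(q)$.*

Given a linear order on the vertices of a graph, a vertex $y$ is *weakly $r$-reachable* from $x$ if $y$ is the least vertex on some $x$–$y$ path with at most $r$ edges. Let $\mathrm{WReach}_r(x)$ be the set of such vertices. It contains $x$.

**Theorem 6** ([20, Theorem 1.4]). *Every $K_t$-minor-free graph, where $t\ge4$, has a vertex order in which $|\mathrm{WReach}_r(x)|\le\binom{r+t-2}{t-2}(t-3)(2r+1)$ for all $x$.*

The proof in [20] constructs this order by repeated breadth-first search, in polynomial time. We also use the fact that, for a graph of treewidth $t$, a tree decomposition of width $O(t)$ can be found in time $2^{O(t)}n^{O(1)}$; see [14].

**Restricted shortest paths.** Finally, we need the following classical result.

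**Theorem 7** ([19, 23]). *Consider an acyclic digraph with nonnegative arc costs and arc lengths, two of its vertices, and a length bound. In time polynomial in the input size and $1/\varepsilon$, one can decide whether some path between these vertices obeys the bound. If so, one can find such a path whose cost is at most $1+\varepsilon$ times the minimum.*

## 3 Prices for Multi-level Facility Location in general metrics

For a function $R\colon V\to\mathbb R_{\ge0}$ and any $S\subseteq F$, define
$$g_S(v)=\min\{\varphi_S(v),R(v)\},\qquad \mathsf{cap}(S)=\mathsf{open}(S)+\sum_{c\in C}w(c)\,g_S(c).$$
We call $\mathsf{cap}(S)$ the *capped cost*. It is finite even if $S$ contains no chain, and it never exceeds $\mathsf{cost}(S)$.

**Lemma 8.** *In polynomial time one can compute a $1$-Lipschitz function $R\colon V\to\mathbb R_{\ge 0}$ such that:*

1. *the total price $\Psi=\sum_{c\in C}w(c)R(c)$ is at most $9\,\mathrm{OPT}$;*
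2. *given any $S\subseteq F$, one can compute in polynomial time a set $S'\supseteq S$ with $\mathsf{cost}(S')\le\mathsf{cap}(S)$.*

*Proof.* An *offer* is a triple $(u,\rho,P)$, where $u$ is a client, $\rho$ is the distance from $u$ to some client, and $P$ is a chain. Let $B(u,\rho)$ be the set of clients within distance $\rho$ of $u$. The *value* of the offer is
$$\pi(u,\rho,P)=2\rho+\mathsf{len}(u,P)+\frac{\mathsf{open}(P)}{w(B(u,\rho))}.$$
Define
$$R(v)=\min_{(u,\rho,P)}\big(\operatorname{dist}(v,u)+\pi(u,\rho,P)\big).$$
This function is $1$-Lipschitz. For fixed $u$ and $\rho$, finding the best $P$ is a shortest path problem in a layered graph. Hence $R$, and offers attaining it, can be computed in polynomial time.

*The total price.* As in the path reduction of Ageev, Ye and Zhang [2], we replace each tree of the service forest by one chain. Take a tree whose set $A$ of clients is nonempty, and let $\bar\varphi$ be the demand-weighted average of $\varphi^\star$ over $A$. Let $u\in A$ minimize $\varphi^\star$, and let $P$ be the chain on its route. All routes from $A$ end at the same root, so
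$$\operatorname{dist}(c,u)\le\varphi^\star(c)+\varphi^\star(u)\le\varphi^\star(c)+\bar\varphi\qquad\text{for all }c\in A.$$
By Markov's inequality, at least half of the demand of $A$ satisfies $\varphi^\star(c)\le2\bar\varphi$, and thus lies within distance $3\bar\varphi$ of $u$. Let $\rho$ be the largest distance from $u$ to a client that does not exceed $3\bar\varphi$. Then $\pi(u,\rho,P)\le7\bar\varphi+2\,\mathsf{open}(P)/w(A)$. Consequently,
$$\sum_{c\in A}w(c)R(c)\le9\sum_{c\in A}w(c)\varphi^\star(c)+2\,\mathsf{open}(P).$$
Chains from different trees are disjoint, so summing over the trees proves the first assertion.

*Completing a solution.* Suppose some client $c$ has $\varphi_S(c)>R(c)$. Take an offer $(u,\rho,P)$ of value $\pi$ with $R(c)=\operatorname{dist}(c,u)+\pi$, and add $P$ to $S$. Consider any $c'\in B(u,\rho)$. Since $g_S$ is $1$-Lipschitz and $g_S(c)=R(c)$, before the addition we have
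$$g_S(c')\ge R(c)-\operatorname{dist}(c,u)-\rho=\pi-\rho.$$
After the addition,
$$g_{S\cup P}(c')\le\rho+\mathsf{len}(u,P)=\pi-\rho-\frac{\mathsf{open}(P)}{w(B(u,\rho))}.$$
Thus the clients of $B(u,\rho)$ together save at least $\mathsf{open}(P)$. No client pays more, so the capped cost does not increase. Moreover, $\varphi_{S\cup P}(c)\le\operatorname{dist}(c,u)+\mathsf{len}(u,P)\le R(c)$.

After at most $|C|$ such steps we obtain a set $S'$ with $\varphi_{S'}(c)\le R(c)$ for all clients. Then $\mathsf{cost}(S')=\mathsf{cap}(S')\le\mathsf{cap}(S)$. $\square$

From now on $R$ and $\Psi$ are as in Lemma 8. To prove either theorem, it suffices to find a set of capped cost $(1+O(\varepsilon))\mathrm{OPT}$.

**Active clients.** Call a client $c$ *active* if $R(c)>0$ and $\varphi^\star(c)\le(1-2\varepsilon)R(c)$. This notion is used only in the analysis. An inactive client loses little by paying its price:
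$$R(c)\le g_{S^\star}(c)+2\varepsilon R(c)\qquad\text{for every inactive }c.\tag{1}$$
For the active clients we will use the following consequence of the Lipschitz property:
$$\operatorname{dist}(c,v)\le(1-\varepsilon)R(c)\quad\Longrightarrow\quad\varepsilon R(c)\le R(v)\le2R(c).\tag{2}$$

## 4 EPTAS for Multi-level Facility Location in doubling metrics

This section proves Theorem 1.

**Step 1: Merge nearby clients.** Discard the clients of price $0$, which contribute nothing to the capped cost. Scan the others in order of nondecreasing price. If the current client $c$ is within distance $\varepsilon R(c)$ of an existing *terminal*, move its demand to that terminal. Otherwise make $c$ a terminal.

Let $T$ be the set of terminals, $w'$ their demands, and $\mathsf{cap}'$ the capped cost with respect to $w'$. The function $R$ is not recomputed. Define the *mass* of a terminal as $\mu(t)=w'(t)R(t)$. Demand never moves to a point of higher price, so $\mu(T)\le\Psi$. Since $g_S$ is $1$-Lipschitz,
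$$|\mathsf{cap}(S)-\mathsf{cap}'(S)|\le\varepsilon\Psi\qquad\text{for all }S\subseteq F.\tag{3}$$
By construction, distinct terminals satisfy
$$\operatorname{dist}(t,t')>\varepsilon\max\{R(t),R(t')\}.\tag{4}$$

**Step 2: Decompose the terminals.** Let $I$ be the graph on $T$ in which $t$ and $t'$ are adjacent if
$$\operatorname{dist}(t,t')\le R(t)+R(t')\qquad\text{and}\qquad\varepsilon/2\le R(t)/R(t')\le2/\varepsilon.$$

**Claim 1.** *The active terminals of any one tree of the service forest form a clique in $I$.*

*Proof.* Let $z$ be the root of the tree, and let $t,t'$ be active terminals in it. Then $\operatorname{dist}(t,z)\le(1-2\varepsilon)R(t)$, and likewise for $t'$. This gives the bound on $\operatorname{dist}(t,t')$. By (2), $\varepsilon R(t)\le R(z)\le2R(t')$, and symmetrically $\varepsilon R(t')\le 2R(t)$. $\lrcorner$

**Claim 2.** *In time polynomial in $n$, $2^d$ and $1/\varepsilon$, one can compute a set $X\subseteq T$ with $\mu(X)\le2\varepsilon\Psi$ and a tree decomposition of $I-X$ with bags of size at most $\beta=(2^d/\varepsilon)^{O(d)}$.*

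*Proof.* The *scale* of a terminal $t$ is $\lceil\log R(t)\rceil$. Put $L=\log(2/\varepsilon)$ and $M=L/\varepsilon$. The scales of adjacent terminals differ by at most $L$. Split the residues modulo $M$ into $1/\varepsilon$ blocks of $L$ consecutive residues. Choose the block whose terminals have the least mass, and put these terminals into $X$. Their mass is at most $\varepsilon\Psi$.

The remaining scales form *bands* of fewer than $M$ consecutive integers, and no edge of $I$ joins two bands. We may therefore treat each band separately. Fix a band and let $U$ be its set of terminals. For a scale $i$ of the band, let $U_i$ consist of the terminals of $U$ of scale at most $i$. Adjacent terminals of $U_i$ are at distance at most $2^{i+1}$.

Put $N=\lceil8^dM/\varepsilon\rceil$ and $\Delta_i=N2^{i+1}$. Let $Z_i$ be a maximal subset of $U_i$ with pairwise distances greater than $\Delta_i$. For every $z\in Z_i$, consider the $N$ disjoint annuli
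$$\{t\in U_i:\ \Delta_i+(j-1)2^{i+1}<\operatorname{dist}(z,t)\le\Delta_i+j2^{i+1}\},\qquad j=1,\dots,N,$$
and add the one of least mass to $X$. By the packing bound, every terminal is within distance $2\Delta_i$ of at most $8^d$ points of $Z_i$. Hence the mass added for scale $i$ is at most $8^d\mu(U)/N\le\varepsilon\mu(U)/M$. Over all scales and bands this amounts to at most $\varepsilon\Psi$.

Let $Y$ be a component of $I[U_i\setminus X]$. It contains a terminal within distance $\Delta_i$ of some $z\in Z_i$. No edge of $I[U_i]$ can jump over the annulus removed around $z$, so $Y$ lies within distance $2\Delta_i$ of $z$. By (4), terminals of scale exactly $i$ are more than $\varepsilon2^{i-1}$ apart. Hence $Y$ contains at most $(32N/\varepsilon)^d$ of them.

The nodes of the decomposition are the pairs $(i,Y)$ as above. Unless $i$ is the top scale of the band, the parent of $(i,Y)$ is the pair $(i+1,Y')$ with $Y\subseteq Y'$. The bag of $(i,Y)$ consists of the terminals of scale $i$ in $Y$, together with the bag of the parent.

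Every terminal then appears in the bags of a subtree. Consider an edge $tt'$ whose ends have scales $i\le i'$, respectively. Both ends lie in one component of $I[U_{i'}\setminus X]$, so both belong to the bag of the node $(i,Y)$ with $t\in Y$. Joining the roots arbitrarily gives a tree decomposition, with bags of size at most $M(32N/\varepsilon)^d=(2^d/\varepsilon)^{O(d)}$. $\lrcorner$

**Step 3: Solve the groups.** A *group* is a nonempty subset of a bag. For a group $A$ and a facility $f\in F_i$, we compute a cost $D(f,A)$ of bringing $A$ to $f$ through the levels $1,\dots,i-1$. For $i=1$, put $D(f,A)=\sum_{t\in A}w'(t)\operatorname{dist}(t,f)$. For $i>1$, let $D(f,A)$ be the smaller of
$$\min_{f'\in F_{i-1}}\big(D(f',A)+\mathsf{open}(f')+w'(A)\operatorname{dist}(f',f)\big)$$
and
$$\min_{\emptyset\ne A'\subsetneq A}\big(D(f,A')+D(f,A\setminus A')\big).$$
Finally, let
$$\mathsf{val}(A)=\min\Big\{\mu(A),\ \min_{f\in F_k}\big(D(f,A)+\mathsf{open}(f)\big)\Big\}.$$
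All these values can be computed in time $2^{O(\beta)}n^{O(1)}$.

Unfolding the recurrence gives a chain for each terminal of $A$, and every facility used is paid for at least once. The option $\mu(A)$ corresponds to opening nothing. In both cases we obtain a set $S_A$ with
$$\mathsf{open}(S_A)+\sum_{t\in A}w'(t)\,g_{S_A}(t)\le\mathsf{val}(A).\tag{5}$$

Conversely, suppose that $A$ is contained in one tree of the service forest, and let $S_0$ be the set of facilities of that tree. The recurrence can follow this tree: at each facility, the second rule splits the terminals among the children, and the first rule moves to a child. Every facility is then paid for at most once, so
$$\mathsf{val}(A)\le\mathsf{open}(S_0)+\sum_{t\in A}w'(t)\,\varphi^\star(t).\tag{6}$$

**Step 4: Choose the groups.** We find a family $\mathcal A$ of groups that covers $T\setminus X$ and has minimum total value. This is done by dynamic programming on a nice version of the decomposition. For every node and every subset $Y$ of its bag, we store the cheapest way to cover $Y$, and all terminals forgotten below the node, by groups from the bags of its subtree. This takes time $2^{O(\beta)}n^{O(1)}$.

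We put $S=\bigcup_{A\in\mathcal A}S_A$ and output the completion of $S$ given by Lemma 8.

**Approximation factor.** Consider the following cover of $T\setminus X$. From every tree of the service forest, take the set of its active terminals outside $X$, if this set is nonempty. By Claim 1 it is a clique of $I-X$, so it lies in a bag and is a group. Cover each inactive terminal $t\notin X$ by the group $\{t\}$, which has value at most $\mu(t)$.

By (1) and (6), this cover has total value at most $\mathsf{cap}'(S^\star)+2\varepsilon\Psi$. Adding facilities never increases $g_S$, so (5) gives
$$\mathsf{cap}'(S)\le\mu(X)+\sum_{A\in\mathcal A}\mathsf{val}(A)\le\mathsf{cap}'(S^\star)+4\varepsilon\Psi.$$
Applying (3) twice, we obtain $\mathsf{cap}(S)\le\mathrm{OPT}+6\varepsilon\Psi\le(1+54\varepsilon)\mathrm{OPT}$. This proves Theorem 1.

## 5 Approximation scheme for Multi-level Facility Location in minor-free graphs

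We now prove Theorem 2. Let $G$ be the input graph. We begin with a structural lemma, which is needed only for the analysis.

### 5.1 Routes with few legs

A *leg forest* is a rooted forest with the following additional data.

- Every node $m$ has a location in $V$ and a number $\mathsf{stage}(m)\in\{0,\dots,k\}$. Roots have stage $k$.
- Every node $m$ with a parent $m'$ has a *leg* $W_m$, which is a walk in $G$ from the location of $m$ to the location of $m'$.
- Along $W_m$, one facility of each of the levels $\mathsf{stage}(m)+1,\dots,\mathsf{stage}(m')$ is *marked*, in this order. If $\mathsf{stage}(m')\le\mathsf{stage}(m)$, nothing is marked.

The stage is the number of levels that are regarded as completed. The *opening cost* of a leg forest is the sum, over all legs, of the opening costs of the marked facilities. We write $|W|$ for the length of a walk $W$, and we identify a node with its location in the arguments of $\operatorname{dist}$ and $R$. Put
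$$s=\min\{k+1,\ \lceil5\varepsilon^{-2}\log n\rceil\}.$$

**Lemma 9.** *There is a leg forest of opening cost at most $\mathsf{open}(S^\star)$ in which every active client $c$ is a node of stage $0$, and the path from $c$ to its root consists of at most $s$ legs, of total length at most $\varphi^\star(c)+\varepsilon R(c)$.*

*Proof.* Restrict the service forest to the routes of the active clients. Above every facility of level $k$, add a new root of stage $k$ at the same location. Give stage $0$ to the clients and stage $i-1$ to the facilities of level $i$. Use shortest paths as legs, and mark every facility at the start of its own leg. In this leg forest, which we call *old*, every route has $k+1$ legs. This proves the lemma when $s=k+1$.

Otherwise we compress the old forest. At every non-leaf node, declare *heavy* the edge to one child with the most leaves below it. The other edges are *light*. The heavy edges partition the nodes into *heavy paths*, each starting at a leaf. Every route contains at most $\log n$ light edges.

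Let $\gamma=\varepsilon/(4\log n)$. Traverse each heavy path upwards and *select* some of its nodes. Select the first node. Afterwards, select a node if it is a root, or if its distance along the path from the last selected node $p$ exceeds $\gamma R(p)$.

For a node $y$, let $\hat y$ be the last selected node at or before $y$ on its heavy path. Then $\mathsf{stage}(\hat y)\le\mathsf{stage}(y)$, and the path from $\hat y$ to $y$ has length at most $\gamma R(\hat y)$. The nodes $y$ with $\hat y=p$ form the *segment* of $p$.

The new forest is obtained by contracting each segment to its selected node. Let $p$ be a selected node that is not a root, and let $y$ be the old parent of the last node of its segment. The new parent of $p$ is $\hat y$. The new leg of $p$ follows the old legs from $p$ to $y$, and then goes back along the heavy path from $y$ to $\hat y$.

The old legs from $p$ to $y$ carry marks of the levels $\mathsf{stage}(p)+1,\dots,\mathsf{stage}(y)$. We keep those of level at most $\mathsf{stage}(\hat y)$. This gives a leg forest. Its opening cost is at most $\mathsf{open}(S^\star)$, because the segments are disjoint. Active clients are leaves of the old forest, so they are selected.

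Fix an active client $c$. If its old route enters a segment by a heavy edge, then it enters at the selected node, and the new route makes no detour. If it enters by a light edge at a node $y$, then the new route gains at most $2\gamma R(\hat y)$ in length. Here
$$(1-\gamma)R(\hat y)\le R(y)\le(2-2\varepsilon)R(c),$$
so $R(\hat y)\le2R(c)$. The total gain is at most $4\gamma R(c)\log n=\varepsilon R(c)$.

It remains to count the segments met by the old route. If the route contains $j$ selected nodes of some heavy path, then it meets at most $j+1$ segments of that path. By (2), consecutive ones among these $j$ nodes are more than $\gamma\varepsilon R(c)$ apart along the route, unless the later one is the root. The route has length at most $R(c)$ and meets at most $\log n+1$ heavy paths. Hence it meets at most $2(\log n+1)+1+1/(\gamma\varepsilon)$ segments. The number of new legs is one less than the number of segments, so it is at most $5\varepsilon^{-2}\log n$. $\square$

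From now on, legs and routes refer to the forest of Lemma 9. The route of an active client $c$ has length at most $(1-\varepsilon)R(c)$. Therefore, by (2),
$$\varepsilon R(c)\le R(v)\le2R(c)\qquad\text{for every vertex }v\text{ on a leg of the route of }c.\tag{7}$$

### 5.2 The algorithm

**Step 1: Rescale the graph and place portals.** Let $G'$ be the subgraph of $G$ induced by the vertices of positive price. An edge $uv$ of length $\ell$ in $G$ receives length $\ell/\min\{R(u),R(v)\}$ in $G'$. We write $\operatorname{dist}'$ for distances in $G'$. By (7), the route of an active client is a walk in $G'$ of length at most $1/\varepsilon$.

**Claim 3.** *If $\operatorname{dist}'(u,v)\le\eta\le1/2$, then $\operatorname{dist}(u,v)\le2\eta R(u)$.*

*Proof.* Let $u=u_0,\dots,u_j=v$ be a shortest path in $G'$. Let $\ell_i$ and $\ell_i'$ be the lengths of the edge $u_iu_{i+1}$ in $G$ and in $G'$. Then $\ell_i\le\ell_i'R(u_i)$, and hence $R(u_{i+1})\le(1+\ell_i')R(u_i)$. It follows that $R(u_i)\le e^{\eta}R(u)\le2R(u)$ for all $i$. Thus $\sum_i\ell_i\le2\eta R(u)$. $\lrcorner$

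Apply Theorem 4 to $G'$ with
$$\delta=\varepsilon/(48s),$$
and let $Q$ be the contracted graph. It is a minor of $G$, so it is $H$-minor-free. In every cluster $x$, choose a vertex $z_x$ as its *portal*.

Say that $x$ is *near* a vertex $v$ if $\operatorname{dist}'(v,z_x)\le2\delta$. Every cluster is near its own vertices. If $x$ is near $v$, then $\operatorname{dist}(v,z_x)\le4\delta R(v)$ by Claim 3, and so $R(v)/2\le R(z_x)\le2R(v)$. If, in addition, $v$ lies on the route of an active client $c$, then (7) gives
$$\operatorname{dist}(v,z_x)\le8\delta R(c)\qquad\text{and}\qquad\varepsilon R(c)/2\le R(z_x)\le4R(c).\tag{8}$$

Put $r=(h+1)\big(1+\lceil1/(\varepsilon\delta)\rceil\big)$.

**Claim 4.** *Let $W$ be a leg on the route of an active client. The clusters containing the ends of $W$ are joined in $Q$ by a path with at most $r$ edges, each of whose clusters is near some vertex of $W$.*

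*Proof.* We traverse $W$ in rounds. A round starts at a vertex $u$ and follows the longest subwalk of $G'$-length at most $\delta$, ending at some vertex $v$. Unless $W$ has ended, the round then follows one more edge.

By Theorem 4, the clusters of $u$ and $v$ are joined by a path with at most $h$ edges. Each cluster of this path has diameter at most $\delta$ and contains a vertex within $G'$-distance $\delta$ of $u$, so it is near $u$. The extra edge of the round contributes at most one edge of $Q$.

Every round but the last covers $G'$-length more than $\delta$, so there are at most $1+1/(\varepsilon\delta)$ rounds. The resulting walk in $Q$ contains the required path. $\lrcorner$

For each such leg, fix one path as in Claim 4 and call it the *trace* of the leg.

**Step 2: Build a graph of small treewidth.** Apply Theorem 5 to $Q$ with $q=\lceil s(r+1)/\varepsilon\rceil$. An active client is *lost* for an index $j$ if the trace of some leg of its route meets $X_j$. These traces contain at most $s(r+1)\le\varepsilon q$ clusters in total, so each client is lost for at most $\varepsilon q$ indices. Hence, for some $j$,
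$$\sum_{c\text{ lost for }j}w(c)R(c)\le\varepsilon\Psi.\tag{9}$$
The algorithm tries every $j$ and keeps the best outcome. We analyze an index satisfying (9), and call the active clients that are not lost *surviving*.

Order the vertices of $Q-X_j$ by Theorem 6. Let $K$ be the graph on $V(Q)\setminus X_j$ in which two clusters are adjacent if one is weakly $r$-reachable from the other in $Q-X_j$.

**Claim 5.** *A tree decomposition of $K$ of width $(s/\varepsilon)^{O(1)}$ can be computed in time $2^{O(q)}n^{O(1)}$.*

*Proof.* Compute a tree decomposition of $Q-X_j$ of width $O(q)$. Replace every bag $B$ by $\bigcup_{x\in B}\mathrm{WReach}_r(x)$. The new bags have size $q\cdot r^{O(1)}=(s/\varepsilon)^{O(1)}$, and every edge of $K$ is contained in one of them.

For a fixed cluster $y$, the set $\{x: y\in\mathrm{WReach}_r(x)\}$ is connected in $Q-X_j$, because it contains all vertices of every witnessing path. Hence the new bags containing $y$ form a subtree. $\lrcorner$

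**Step 3: Compute the best schedule.** A *slot* is a pair $(x,a)$, where $x\in V(K)$ and $a$ is an integer multiple of $\delta R(z_x)$ with $0\le a\le2R(z_x)/\varepsilon$. We call $a$ the *budget* of the slot. Every cluster has $O(1/(\varepsilon\delta))$ slots.

A *schedule* is a function $\tau$ from the slots to $\{0,\dots,k\}$. The intended meaning of $\tau(x,a)=i$ is that a walk of length at most $a$, starting at $z_x$, can visit open facilities of the levels $i+1,\dots,k$ in order.

A slot $p'=(y,b)$ is a *successor* of a slot $p=(x,a)$ if $b<a$, and $y$ is equal to $x$ or adjacent to it in $K$. For such a pair and for $i,i'\in\{0,\dots,k\}$, a *link* is a sequence $f_{i+1},\dots,f_{i'}$ of facilities of the indicated levels such that visiting
$$z_x,\ f_{i+1},\ \dots,\ f_{i'},\ z_y$$
in this order takes length at most $a-b$. The sequence is empty if $i'\le i$.

Finding a link of minimum opening cost is a restricted shortest path problem in a layered digraph. By Theorem 7, we compute a link whose opening cost $\lambda(p,i,p',i')$ is within a factor $1+\varepsilon$ of the minimum. If no link exists, we put $\lambda(p,i,p',i')=+\infty$.

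The *value* of a schedule is
$$\mathsf{val}(\tau)=\sum_{p:\ \tau(p)<k}\ \min_{p'\text{ successor of }p}\lambda\big(p,\tau(p),p',\tau(p')\big)\ +\ \sum_{c\in C}w(c)\,\mathsf{pay}_\tau(c),$$
where an empty minimum is $+\infty$. Here $\mathsf{pay}_\tau(c)$ is the minimum of $R(c)$ and of all numbers $\operatorname{dist}(c,z_x)+a$, taken over the slots $(x,a)$ with $c\in x$ and $\tau(x,a)=0$.

We compute a schedule of minimum value by dynamic programming on a nice version of the decomposition from Claim 5. For every slot $p$ of every cluster in the current bag, the state stores $\tau(p)$ and one bit recording whether a successor of $p$ has already been chosen and paid for. The transitions are as follows.

- A successor may be chosen in any bag that contains both clusters.
- At a join node, the values of $\tau$ must agree, and each slot may have been paid for in at most one branch.
- When a cluster is forgotten, each of its slots with $\tau(p)<k$ must have been paid for, and we add the payments of its clients.

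Clients outside the clusters of $K$ contribute a term independent of $\tau$. A bag has $(s/\varepsilon)^{O(1)}$ slots, so the running time is $(2k+2)^{(s/\varepsilon)^{O(1)}}n^{O(1)}$. Since $s=O(\kappa/\varepsilon^2)$ and $\log(2k+2)=O(\kappa)$, this is $2^{(\kappa/\varepsilon)^{O(1)}}n^{O(1)}$.

Let $S$ be the union of the links chosen for the best schedule. We output the completion of $S$ given by Lemma 8.

**Approximation factor.** We first check that the value of a schedule bounds the capped cost.

**Claim 6.** *If $\tau$ has finite value and $S$ is the union of its chosen links, then $\mathsf{cap}(S)\le\mathsf{val}(\tau)$.*

*Proof.* We show, by induction on the budget, that for every slot $p=(x,a)$ some walk from $z_x$ of length at most $a$ visits facilities of $S$ of the levels $\tau(p)+1,\dots,k$ in order. For $\tau(p)=k$ this is trivial.

Otherwise let $p'=(y,b)$ be the chosen successor. Follow the link from $z_x$ to $z_y$, and then the walk given by induction for $p'$. The total length is at most $(a-b)+b=a$. All required levels are visited in order; if $\tau(p')<\tau(p)$, we ignore the surplus visits.

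Thus $\tau(x,a)=0$ implies $\varphi_S(z_x)\le a$, and so $g_S(c)\le\mathsf{pay}_\tau(c)$ for every client. Finally, $\mathsf{open}(S)$ is at most the first sum in $\mathsf{val}(\tau)$. $\lrcorner$

It remains to exhibit a good schedule.

**Claim 7.** *Some schedule has value at most $(1+\varepsilon)\mathrm{OPT}+3\varepsilon\Psi$.*

*Proof.* Restrict the leg forest to the routes of the surviving clients. The traces of all remaining legs lie in $Q-X_j$.

*Assigning clusters.* For every node $m$, let $x(m)$ be the cluster containing its location. Now split each leg $W_m$ in two, as follows. Let $y$ be the least cluster of its trace, and let $v$ be a vertex of $W_m$ that $y$ is near. Insert a new node at an occurrence of $v$ on $W_m$, and assign the cluster $y$ to it. Its stage is $\mathsf{stage}(m)$ plus the number of marks before the split.

The result is a leg forest of the same opening cost, with at most $2s$ legs on each route. Every node $m$ has a cluster $x(m)\in V(K)$ near its location. The least cluster of a trace is weakly $r$-reachable from both ends of that trace. Hence the clusters of a node and of its parent are equal or adjacent in $K$.

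*Assigning budgets.* Put $a(m)=0$ for every root. For a node $m$ with parent $m'$, let $a(m)$ be the least multiple of $\delta R(z_{x(m)})$ that is strictly greater than
$$a(m')+\operatorname{dist}(z_{x(m)},m)+|W_m|+\operatorname{dist}(m',z_{x(m')}).\tag{10}$$
If $m$ lies on the route of a surviving client $c$, then (8) gives $a(m)-a(m')\le|W_m|+20\delta R(c)$. Summing along the route, and using Lemma 9 and the choice of $\delta$, we obtain
$$\operatorname{dist}(c,z_{x(c)})+a(c)\le\varphi^\star(c)+\varepsilon R(c)+(40s+8)\delta R(c)\le\varphi^\star(c)+2\varepsilon R(c).\tag{11}$$
The right-hand side is at most $R(c)$, because $c$ is active. Budgets decrease towards the root, so by (8) every node $m$ on this route satisfies $a(m)\le R(c)\le2R(z_{x(m)})/\varepsilon$. Therefore $p(m)=(x(m),a(m))$ is a slot.

*The schedule.* Let $\tau(p)$ be the least stage of a node $m$ with $p(m)=p$, or $k$ if there is no such node.

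Suppose that $\tau(p)<k$, and let $m$ be a node attaining this minimum. Then $m$ is not a root, so it has a parent $m'$. The slot $p'=p(m')$ is a successor of $p$, and $\tau(p')\le\mathsf{stage}(m')$. Hence an initial part of the marks on $W_m$ supplies the levels $\tau(p)+1,\dots,\tau(p')$. By (10) and the triangle inequality, these facilities form a link.

Different slots use different nodes $m$, and thus different legs. So the first sum in $\mathsf{val}(\tau)$ is at most $(1+\varepsilon)\,\mathsf{open}(S^\star)$.

A surviving client $c$ has stage $0$, so $\tau(p(c))=0$. By (11), it pays at most $\varphi^\star(c)+2\varepsilon R(c)$. By (1), the same bound holds for every inactive client. By (9), the lost clients contribute at most $\varepsilon\Psi$ in total. Adding up these bounds proves the claim. $\lrcorner$

By Claims 6 and 7 and Lemma 8, the output has cost at most $(1+\varepsilon)\mathrm{OPT}+3\varepsilon\Psi\le(1+28\varepsilon)\mathrm{OPT}$. This proves Theorem 2.
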